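\documentclass[leqno,12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\an}{\mathrm{an}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Ent}{Ent}
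\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[The YTD conjecture for big Mabuchi divisors]
{The Yau-Tian-Donaldson conjecture for polarizations with big Mabuchi divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Yau-Tian-Donaldson conjecture, in its original non-uniform
form, for every polarized $n$-fold $(X,L)$ such that $-(n+1)K_X-\bar SL$ is
big, where $\bar S$ is the average scalar curvature. On manifolds of Fano
type we prove the version for extremal metrics, with $\bar S$ replaced by the
maximum of the extremal affine function, and show that it is enough to test
degenerations with integral central fiber. For $L=-K_X$ the latter hypothesis
is Mabuchi's condition $m_X<1$. The main new tool is a Ding type energy for
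these polarizations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By the theorem of Chen-Donaldson-Sun \cite{CDS} and Tian \cite{Tia},
K-polystability characterizes the Fano manifolds which carry a
K\"ahler-Einstein metric. The Yau-Tian-Donaldson conjecture \cite{Don02}
predicted the same characterization of constant scalar curvature K\"ahler
(cscK) metrics in any polarization, and Sz\'ekelyhidi \cite{Sz} extended it to
Calabi's extremal metrics. In this generality it is false: J.~Liu \cite{Liu}
found a K-polystable fivefold with no extremal metric. Existence is now known
to be equivalent to stronger conditions, which ask for a uniform bound or
involve limits of test configurations \cite{BJ25, DZ, Tr}. It remains to find
the polarizations for which the original statement is true. Apart from
perturbative results and sufficient conditions, the positive answers known to
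us assume either that the polarization is proportional to $K_X$, or a special
structure such as a large symmetry group.

For extremal metrics in the anticanonical class the answer is positive when
the Mabuchi constant satisfies $m_X<1$. Indeed, Apostolov-Lahdili-Nitta
\cite{ALN} and Hisamoto-Nakamura \cite{HN} showed that the extremal metric
then exists precisely when Mabuchi's soliton \cite{Ma} does, and the soliton
is governed by the D-energy and by valuations \cite{HL, BLXZ}.

In this paper we show that the same mechanism works on an explicit open set
of polarizations. Let $X$ be an $n$-dimensional projective manifold, $L$ an
ample line bundle, and $T$ a maximal compact torus among the automorphisms of
$X$ which lift to $L$. Let $P$ be the moment polytope and $\ell\colon P\to\R$
the extremal affine function of Futaki-Mabuchi \cite{FM}. A $T$-invariant
metric in $c_1(L)$ is extremal if and only if its scalar curvature is the
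composition of $\ell$ with the moment map. The average of $\ell$ is
\[
\bar S=n\,\frac{-K_X\cdot L^{n-1}}{L^n},
\]
and $\ell\equiv\bar S$ when the Futaki invariant vanishes.

\begin{dfn}
Put $S_{\max}=\max_P\ell$. The {\em Mabuchi divisor} of $(X,L)$ is
\[
\fM=-(n+1)K_X-S_{\max}L .
\]
\end{dfn}

It does not change when $L$ is rescaled. For $L=-K_X$ one has $S_{\max}=n+m_X$
and $\fM=(1-m_X)(-K_X)$, so that $\fM$ is big exactly when $m_X<1$. Recall
that $X$ is {\em of Fano type} if $-(K_X+B)$ is ample for some klt pair
$(X,B)$. Our main theorem is as follows.

\begin{thm}\label{main}
Assume that $X$ is of Fano type and that $\fM$ is big. The following
conditions are equivalent.
\begin{enumerate}
\item[$(1)$] The class $c_1(L)$ contains an extremal K\"ahler metric.
\item[$(2)$] $(X,L)$ is K-polystable relative to $T$.
\item[$(3)$] $(X,L)$ is K-polystable relative to $T$ with respect to the test
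configurations whose central fiber is reduced and irreducible.
\end{enumerate}
\end{thm}

The proof starts from a choice of a rational number $a$ and a $T$-invariant
effective $\Q$-divisor $\Delta$ with
\begin{equation}\label{choice}
-K_X\sim_\Q aL+\Delta,\qquad (n+1)a>S_{\max}.
\end{equation}
We write the modified K-energy $M$ as an entropy minus a {\em monotone}
energy, which is the sum of a weighted Monge-Amp\`ere energy of $X$ and the
Monge-Amp\`ere energy of $\Delta$. This produces a Ding type functional
$D\leq M$, see Proposition \ref{decomposition}. For $L=-K_X$ and $\Delta=0$ it
is the functional whose critical points are Mabuchi solitons. The key to
Theorem \ref{main} is the following property of its non-Archimedean version.

\begin{thm}\label{key}
Under the assumptions of Theorem \ref{main}, suppose that $(3)$ holds. Then
$(X,\Delta)$ is klt and $D(\phi)\geq0$ for every $T$-invariant
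non-Archimedean potential $\phi$ of finite energy. If $D(\phi)=0$ then, up to
a constant, $\phi$ is generated by an element of the Lie algebra of $T$.
\end{thm}

The energy of $\Delta$ is convex along geodesics and enters $D$ with a minus
sign. Thus one cannot appeal to the geodesic convexity of $D$, on which the
anticanonical theory rests. We use convexity of $M$, and monotonicity as a
substitute on the side of $D$.

For cscK metrics the assumption on $X$ can be dropped.

\begin{thm}\label{cscK}
Let $(X,L)$ be a polarized manifold such that $-(n+1)K_X-\bar SL$ is big. Then
$c_1(L)$ contains a cscK metric if and only if $(X,L)$ is K-polystable.
\end{thm}

We add some remarks on the range of these results. The hypothesis of Theorem
\ref{cscK} defines an open cone of polarizations. It holds near $-K_X$ on
every Fano manifold, and also for the ample classes near $-K_X$ when $-K_X$ is
only nef and big. The cone is not small. If $C$ is a line on a smooth cubic
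surface, then $-K_X+tC$ is ample for $-1<t<1$ and satisfies the hypothesis for
$(2-\sqrt{13})/3<t<3/5$.

Condition $(3)$ is a valuative criterion, of the kind known for $-K_X$ by the
work of Li-Xu \cite{LX}, Fujita \cite{Fuj} and Li \cite{Li}. For instance, if
$T$ is trivial, Dervan-Legendre \cite{DL} showed that it is equivalent to
\[
A_X(F)+\frac1{L^n}\int_0^\infty\Big(\bar S\vol(L-xF)
+\frac{d}{ds}\Big\vert_{s=0}\vol(L+sK_X-xF)\Big)dx>0
\]
for all dreamy prime divisors $F$ over $X$. For toric manifolds $(3)$ always
holds, and Theorem \ref{main} reduces to the sufficient condition of Zhou-Zhu
\cite{ZZ}. Their integration by parts on the polytope is the toric case of our
decomposition of $M$. Delcroix \cite{Del} obtained criteria of the same nature
for spherical varieties. The constant $n+1$ also appears in the sufficient
conditions of Dervan \cite{Der}, who assumes that $-(n+1)K_X-\bar SL$ is nef
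and that the $\alpha$-invariant is large. Some hypothesis on $L$ is needed for
$(3)\Rightarrow(1)$, because of the toric Fano manifold with no extremal
metric in $c_1(X)$ found in \cite{HSY}. We do not claim that ours is optimal,
and we do not treat irrational K\"ahler classes.

The passage from stability to existence follows the scheme of
Berman-Boucksom-Jonsson \cite{BBJ} and uses the theorem of Chen-Cheng
\cite{CC} and He \cite{He}. The equality case of Theorem \ref{key} relies on
the finite generation theorem of Liu-Xu-Zhuang \cite{LXZ}, and we adapt their
construction of complements. Trusiani's theorem \cite{Tr} is used only to
remove the Fano type assumption in Theorem \ref{cscK}.

\section{Preliminary}

\subsection{Energy functionals}

Replacing $L$ by a multiple, we fix a lift of $T$ to $L$ and an invariant
Hermitian metric with curvature form $\omega_0>0$ in $c_1(L)$. We put
$dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, so that Ricci forms lie in
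$c_1(X)$, and $V=L^n$. Let $\cH^T$ be the space of smooth invariant functions
$u$ with $\omega_u=\omega_0+dd^cu>0$, and let $\cE^T$ be its completion for the
distance $d_1$. We write $\MA(u)=V^{-1}\omega_u^n$ and denote the moment map by
$\mu_u\colon X\to P$.

For an affine function $f$ on $P$, let $E_f$ be the primitive of the one-form
$f(\mu_u)\MA(u)$ with $E_f(0)=0$, and put $E=E_1$. The functional $E_f$ extends
continuously to $\cE^T$ and is affine along geodesics. If $f\geq0$ it is convex
along smooth invariant subgeodesics \cite{BW}. The modified K-energy is
\begin{equation}\label{K-energy}
\begin{split}
M(u)={}&\Ent(\MA(u)\vert\MA(0))+E_\ell(u)\\
&-\frac1V\sum_{j=0}^{n-1}\int_Xu\,\Ric(\omega_0)\wedge\omega_0^j\wedge\omega_u^{n-1-j}.
\end{split}
\end{equation}
It is invariant under $T_\C$. It extends to a lower semicontinuous,
geodesically convex functional on $\cE^T$, and every $u\in\cE^T$ is a limit of
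some $u_j\in\cH^T$ with $M(u_j)\to M(u)$. See \cite{BB, BDL17}, and \cite{AJL}
for the invariant setting. We let $T_\C$ act isometrically on the potentials
normalized by $E=0$, and denote the orbit of $0$ by $O$.

\begin{lem}\label{ray}
If $c_1(L)$ contains no extremal metric, there is a geodesic ray
$(u_t)_{t\geq0}$ in $\cE^T$ such that $u_0=0$, $E(u_t)=0$, $M(u_t)\leq0$ and
$d_1(u_t,O)\to\infty$.
\end{lem}

\begin{proof}
This is standard. An inequality $M\geq\e\,d_1(\cdot,O)-C$ on normalized
potentials in $\cH^T$ implies that an extremal metric exists \cite{CC, He};
see also \cite{DJL}. Hence there are normalized $u^j\in\cH^T$ with
\[
r_j:=d_1(0,u^j)\leq d_1(u^j,O)+1,\qquad M(u^j)\leq r_j/j-j.
\]
Since $M$ is bounded below on bounded sets, $r_j\to\infty$. The unit speed
geodesic from $0$ to $u^j$ satisfies $M(u^j_t)\leq t/j$ by convexity, and
$d_1(u^j_t,O)\geq t-1$ by the triangle inequality. By the compactness of
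bounded sets of bounded entropy \cite{BBEGZ}, a subsequence converges to the
required ray.
\end{proof}

\subsection{Valuations}

A valuation means a real valuation of $K=\C(X)$ which is trivial on $\C$. The
trivial valuation is allowed. For an effective $\Q$-divisor $B$ we write
$A_B(v)=A_X(v)-v(B)$ for the log discrepancy.

One has $K=K^T(t_1,\dots,t_d)$, where $d=\dim T$ and the $t_i$ are weight
vectors. A valuation $v$ is invariant if and only if
\begin{equation}\label{Gauss}
v\Big(\sum_{m}f_mt^m\Big)=\min_m v(f_mt^m)\qquad(f_m\in K^T).
\end{equation}
An invariant valuation is called {\em toric} if it is trivial on $K^T$. The
toric valuations are those generated by the Lie algebra of $T$.

\begin{lem}\label{invariant}
\begin{enumerate}
\item[$(1)$] For every valuation $w$ there is an invariant valuation $\bar w$
which agrees with $w$ on all weight vectors of $K$ and of $H^0(X,kL)$. It
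satisfies $A_X(\bar w)\leq A_X(w)$, and it is quasi-monomial if $w$ is.
\item[$(2)$] A nontrivial invariant quasi-monomial valuation is monomial on
some equivariant log smooth model over $X$, with weights which are positive
and linearly independent over $\Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Define $\bar w$ by using the values $w(f_mt^m)$ in \eqref{Gauss}. Given finitely
many weight vectors, take an equivariant log resolution of their divisors. The
retraction of $w$ to the monomial valuations of this model is invariant,
agrees with $w$ on the given vectors, and has log discrepancy at most
$A_X(w)$. These retractions converge to $\bar w$, and $A_X$ is lower
semicontinuous \cite{JM}. This gives the inequality.

Quasi-monomial valuations are the Abhyankar valuations, and this property
passes to subfields. So if $w$ is quasi-monomial, its restriction to $K^T$ is
monomial on a log smooth model $Z$ of $K^T$. Then $\bar w$ is monomial on
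$Z\times(\P^1)^d$, and hence on an equivariant log smooth model which dominates
both this variety and $X$. Blowing up strata makes the weights independent;
see \cite[Sections 3 and 4]{JM}.
\end{proof}

A prime divisor $F$ over $X$ is {\em dreamy} if $\bigoplus_{k,j\geq0}H^0(kL-jF)$
is finitely generated.

\begin{lem}\label{extract}
Let $(X,B)$ be an lc pair with $-(K_X+B)$ ample, and let $F_i$ be finitely many
prime divisors over $X$ with $A_B(F_i)<1$. There is a birational morphism
$Z\to X$ from a $\Q$-factorial variety of Fano type whose exceptional divisors
are exactly the $F_i$ which do not lie on $X$. Each $F_i$ is dreamy.
\end{lem}

\begin{proof}
As $X$ is smooth, we may decrease $B$ slightly and assume that the pair is
klt. Then $Z$ exists by \cite[Corollary 1.4.3]{BCHM}. The crepant boundary on $Z$
is effective and klt, with nef and big anti-log canonical divisor. So $Z$ is of
Fano type, and \cite[Corollary 1.3.2]{BCHM} gives the finite generation.
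\end{proof}

\subsection{Non-Archimedean potentials and stability}

Let $s_1,\dots,s_N\in H^0(X,kL)$ be weight vectors without common zeros. For
$\lambda\in\R^N$ we define functions on the Berkovich space $X^\an$ and on $X$ by
\begin{equation}\label{FS}
\psi_\lambda(w)=\frac1k\max_i\big(\lambda_i-w(s_i)\big),\qquad
\chi_\lambda=\frac1k\log\sum_ie^{\lambda_i}\vert s_i\vert^2 .
\end{equation}
Let $\cH^T_\NA$ be the set of all $\psi_\lambda$ with $\lambda$ rational, for varying
$k$ and $s_i$. The value of an energy at $\psi_\lambda$ is its slope at infinity
along $t\mapsto\chi_{t\lambda}$. Let $\cE^T_\NA$ be the set of limits of
decreasing sequences in $\cH^T_\NA$ along which $E$ is bounded. We use the
following facts. The first two are due to Boucksom-Jonsson
\cite{BJ22, BJ1}, and the third is contained in \cite[Sections 4--6]{BBJ}.

\begin{enumerate}
\item[(P1)] Each $\phi\in\cE^T_\NA$ has a Monge-Amp\`ere measure $\MA(\phi)$ on
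$X^\an$, which determines $\phi$ up to a constant. If $\phi_j\geq\phi$ and
$E(\phi_j)\to E(\phi)$, then $\MA(\phi_j)\to\MA(\phi)$ weakly and
$\int\phi_j\MA(\phi_j)\to\int\phi\MA(\phi)$.

\item[(P2)] Let $v$ be an invariant valuation with $A_X(v)<\infty$. The function
\[
\phi_v(w)=\sup\big\{k^{-1}(v(s)-w(s)) : k\geq1,\ 0\neq s\in H^0(X,kL)\big\}
\]
is a uniform limit of elements of $\cH^T_\NA$. It satisfies $\phi_v\geq0$,
$\phi_v(v)=0$ and $\MA(\phi_v)=\delta_v$. For all $\phi\in\cE^T_\NA$ the value
$\phi(v)$ is finite and
\[
\phi\leq\phi_v+\phi(v).
\]
The energy $E(\phi_v)$ is the limit of the average of $v(s)/k$ over a basis of
$H^0(X,kL)$ compatible with $v$. It is positive if $v$ is nontrivial.

\item[(P3)] A geodesic ray $(u_t)$ in $\cE^T$ with $u_0=0$ has a potential
$\phi\in\cE^T_\NA$, and $E(\phi)\geq\lim E(u_t)/t$. When equality holds the ray is
called maximal, and it is determined by $\phi$. If
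$\phi\leq\psi_\lambda\in\cH^T_\NA$, then $u_t\leq\chi_{t\lambda}+O(1)$. The same comparison
holds between two rays of the form $\chi_{t\lambda}$.
\end{enumerate}

The rays generated by the Lie algebra of $T$ are maximal. Up to constants,
their potentials are the $\phi_v$ with $v$ toric.

Test configurations are assumed to be normal, ample and, unless we say
otherwise, $T$-equivariant. Each defines some $\psi\in\cH^T_\NA$. After
compactification and pull-back, $\psi$ is represented by a semiample model
$(\cX,\cL)$ over $\P^1$ with a morphism $p\colon\cX\to X$. Put
$R_\Theta(\psi)=V^{-1}(p^*\Theta\cdot\cL^n)$ for a $\Q$-divisor $\Theta$, and
\begin{equation}\label{MNA}
M(\psi)=\int A_X\MA(\psi)+R_{K_X}(\psi)+E_\ell(\psi).
\end{equation}
If the central fiber is reduced, this is the relative Donaldson-Futaki
invariant of \cite{Sz}, up to normalization; see \cite{BHJ17, Yao}. We say that
$(X,L)$ is {\em K-polystable relative to $T$} if the relative invariant is
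non-negative and vanishes only for product configurations.

If $F$ is invariant and dreamy, then $\phi_F:=\phi_{\ord_F}$ belongs to
$\cH^T_\NA$ and comes from a test configuration with reduced and irreducible
central fiber \cite{BHJ17, DL}. Since $T$ is maximal, this configuration is a
product only if $\ord_F$ is toric.

\section{D-energy for a general polarization}

From now on $\fM$ is big. Choose a rational $a>S_{\max}/(n+1)$ such that
$-K_X-aL$ is still big. A weight vector in the sections of a multiple of this
divisor gives an invariant $\Delta$ as in \eqref{choice}. We put
\[
g=(n+1)a-\ell,\qquad c=\min_Pg>0 .
\]

\subsection{Decomposition of the K-energy}

For a smooth invariant $u$ with $\omega_u\geq0$ define
\[
E_\Delta(u)=\frac1V\sum_{j=0}^{n-1}\int_\Delta u\,\omega_0^j\wedge\omega_u^{n-1-j},
\qquad G(u)=E_g(u)+E_\Delta(u).
\]

\begin{lem}\label{monotone}
\begin{enumerate}
\item[$(1)$] $G(u+b)=G(u)+ab$ for $b\in\R$, and $a>0$.
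\item[$(2)$] If $u\leq u'$, then $G(u')\geq G(u)+c\,(E(u')-E(u))$.
\item[$(3)$] The function $\lambda\mapsto G(\chi_\lambda)$ is convex.
\end{enumerate}
\end{lem}

\begin{proof}
The differential of $G$ at $u$ is the measure
\[
g(\mu_u)\MA(u)+nV^{-1}[\Delta]\wedge\omega_u^{n-1}\ \geq\ c\MA(u).
\]
Its total mass is $\big((n+1)a-\bar S\big)+(\bar S-na)=a$. This proves $(1)$, and
$(2)$ follows by integration along the affine segment from $u$ to $u'$. For
$(3)$, note that $\chi_\lambda$ is a subgeodesic along every line in $\R^N$. Both
$E_g$ and the Monge-Amp\`ere energies of the components of $\Delta$ are convex
along subgeodesics.
\end{proof}

By the Poincar\'e-Lelong formula there is a function $\rho$, with logarithmic
poles along $\Delta$, such that
\[
\Ric(\omega_0)=a\omega_0+[\Delta]+dd^c\rho,\qquad\int_X\rho\MA(0)=0 .
\]
The measure $\nu=e^\rho\MA(0)$ is finite if and only if $(X,\Delta)$ is klt. In
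that case we put
\[
\Lambda(u)=-\log\int_Xe^{-au}d\nu,\qquad D(u)=\Lambda(u)-G(u).
\]

\begin{prop}\label{decomposition}
For $u\in\cH^T$,
\[
M(u)=\int_X\log\Big(\frac{\MA(u)}{e^{-au}\nu}\Big)\MA(u)-G(u).
\]
In particular $M\geq D$ if $(X,\Delta)$ is klt.
\end{prop}

\begin{proof}
Insert the expression for $\Ric(\omega_0)$ into the sum in \eqref{K-energy}. The
three terms $a\omega_0$, $[\Delta]$ and $dd^c\rho$ contribute respectively
\[
(n+1)aE(u)-a\int_Xu\MA(u),\qquad E_\Delta(u),\qquad\int_X\rho\MA(u),
\]
the last one after integration by parts. Since $(n+1)aE-E_\ell=E_g$, we obtain
the formula. The inequality is Jensen's.
\end{proof}

\subsection{Non-Archimedean D-energy}

For $\psi_\lambda\in\cH^T_\NA$ the slope $G(\psi_\lambda)=\lim G(\chi_{t\lambda})/t$ exists by
convexity. By (P3) it depends only on the function $\psi_\lambda$, and
properties $(1)$ and $(2)$ of Lemma \ref{monotone} pass to the slopes. For
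$\phi\in\cE^T_\NA$ we put
\[
G(\phi)=\lim_jG(\psi_j)\in[-\infty,\infty),
\]
where $\psi_j\in\cH^T_\NA$ decreases to $\phi$. Dini's lemma shows that the limit
is independent of the sequence, and that $(1)$ and $(2)$ hold on $\cE^T_\NA$. In
particular $G$ is Lipschitz for the uniform norm. So the slope formula for
$G(\psi_\lambda)$ holds for real $\lambda$ as well, and
\begin{equation}\label{convex}
\lambda\longmapsto G(\psi_\lambda)\quad\text{is convex and positively homogeneous on }\R^N.
\end{equation}

For $\phi\in\cE^T_\NA$ and an invariant valuation $v$ with $A_X(v)<\infty$ we define
\begin{gather*}
\Lambda(\phi)=\inf_w\big(A_\Delta(w)+a\phi(w)\big),\qquad D(\phi)=\Lambda(\phi)-G(\phi),\\
\beta(v)=A_\Delta(v)-G(\phi_v).
\end{gather*}
We use $D$ only when $(X,\Delta)$ is klt, and agree that $D(\phi)=+\infty$ if
$G(\phi)=-\infty$. The infimum is over the valuations with $A_X(w)<\infty$. Since
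$\phi(\bar w)=\phi(w)$ and $\bar w(\Delta)=w(\Delta)$, Lemma \ref{invariant} shows that
it may be restricted to invariant ones. Note that $\beta(\sigma v)=\sigma\beta(v)$ for
$\sigma>0$.

\begin{prop}\label{NAdecomposition}
For $\psi\in\cH^T_\NA$,
\[
M(\psi)=\int(A_\Delta+a\psi)\MA(\psi)-G(\psi).
\]
In particular $M(\phi_F)=\beta(\ord_F)$ for an invariant dreamy divisor $F$.
\end{prop}

\begin{proof}
Represent $\psi$ by $(\cX,\cL)$. Write $\cX_0=\sum b_iF_i$, and let $v_i$ be the
restriction of $b_i^{-1}\ord_{F_i}$ to $K$. Then
$\MA(\psi)=V^{-1}\sum b_i(F_i\cdot\cL^n)\delta_{v_i}$ and
\[
\cL=p^*L+\sum_ib_i\psi(v_i)F_i,\qquad
p^*\Delta=\cD+\sum_ib_iv_i(\Delta)F_i,
\]
where $\cD$ is the horizontal part of $p^*\Delta$. Intersecting with $\cL^n$ gives
\begin{align*}
R_L(\psi)&=(n+1)E(\psi)-\int\psi\MA(\psi),\\
R_\Delta(\psi)&=V^{-1}(\cD\cdot\cL^n)+\int v(\Delta)\MA(\psi).
\end{align*}
The number $V^{-1}(\cD\cdot\cL^n)$ is the slope of $E_\Delta$, by the slope formula
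for the Monge-Amp\`ere energy \cite{BHJ19} applied to the components of
$\Delta$. Now substitute $R_{K_X}=-aR_L-R_\Delta$ in \eqref{MNA}. The last assertion
follows from (P2).
\end{proof}

Consequently, condition $(3)$ of Theorem \ref{main} implies
\begin{equation}\label{valuative}
\begin{gathered}
\beta(\ord_F)\geq0\ \text{ for every invariant dreamy }F,\\
\text{with equality only if }\ord_F\text{ is toric.}
\end{gathered}
\end{equation}

\section{Estimate of $D$ by dreamy divisors}

In this section we prove the inequality in Theorem \ref{key}, with a remainder
term. The following lemma is a finite dimensional version of the log canonical
slope of Xu-Zhuang \cite{XZ}.

\begin{lem}\label{LP}
Let $\psi\in\cH^T_\NA$ and let $x<\max\psi$ be rational. There are arbitrarily
large $m$ and an invariant linear system in $\vert mL\vert$, with base ideal $I$,
such that
\[
w(I)/m\geq x-\psi(w)
\]
for every valuation $w$. If $w(I)>0$, equality holds for some positive multiple
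of $w$.
\end{lem}

\begin{proof}
Write $\psi=\psi_\lambda$ as in \eqref{FS}. The rational polytope
\[
Q=\Big\{q\in\R^N_{\geq0}:\sum q_i=1,\ \sum q_i\lambda_i\geq kx\Big\}
\]
is non-empty. Take $m$ such that $mq/k$ is integral for each vertex $q$ of $Q$,
and consider the system spanned by the corresponding monomials
$\prod s_i^{mq_i/k}$. Duality in linear programming gives
\[
\frac{w(I)}m=\min_{q\in Q}\frac1k\sum_iq_iw(s_i)
=\max_{\sigma\geq0}\Big(\sigma x-\frac1k\max_i\big(\sigma\lambda_i-w(s_i)\big)\Big).
\]
The choice $\sigma=1$ gives the inequality. The value at $\sigma=0$ is zero. So if
$w(I)>0$, the maximum is attained at some $\sigma>0$, and equality holds for
$w/\sigma$.
\end{proof}

For $\phi\in\cE^T_\NA$ and an invariant $w$ with $A_X(w)<\infty$, put
\[
J(w,\phi)=E(\phi_w)+\phi(w)-E(\phi).
\]
It is non-negative by (P2).

\begin{prop}\label{gap}
Assume that $X$ is of Fano type and that $\beta(\ord_F)\geq0$ for every invariant
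dreamy $F$. Then $(X,\Delta)$ is klt. For every invariant $w$ with
$A_X(w)<\infty$ and every $\phi\in\cE^T_\NA$, we have $\beta(w)\geq0$ and
\begin{equation}\label{gapineq}
A_\Delta(w)+a\phi(w)\geq G(\phi)+c\,J(w,\phi).
\end{equation}
In particular $D\geq0$ on $\cE^T_\NA$.
\end{prop}

\begin{proof}
Suppose that $(X,\Delta)$ is not klt. Take a klt pair $(X,B)$ with $-(K_X+B)$
ample, and let $\fb$ be the base ideal of $\vert mB\vert$ for a sufficiently
divisible $m$. It is invariant, and $(X,\fb^{1/m})$ is klt. Let $s\in(0,1]$ be the
first value for which $(X,s\Delta+\fb^{(1-s)/m})$ is not klt. An equivariant log
resolution provides an invariant lc place $F$ of this pair, and necessarily
$A_\Delta(F)\leq0$. Replacing $\fb$ by a general member of $\vert mB\vert$, we see from
Lemma \ref{extract} that $F$ is dreamy. On the other hand $\phi_F\geq0$ gives
$G(\phi_F)\geq cE(\phi_F)>0$. Hence $\beta(\ord_F)<0$, a contradiction.

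Next suppose that $D(\psi)<0$ for some $\psi\in\cH^T_\NA$. Choose a rational $x$
with
\[
\Lambda(\psi)<ax<G(\psi).
\]
Then $x<\max\psi$ by monotonicity. Let $I$ and $m$ be as in Lemma \ref{LP}. There
is a valuation $w_0$ with $A_\Delta(w_0)<a(x-\psi(w_0))\leq a\,w_0(I)/m$, so that
\[
a_0:=m\lct(X,\Delta;I)<a .
\]
Let $F$ be an invariant divisor computing this threshold. Since $(a-a_0)L$ is
ample, Lemma \ref{extract} applies to $\Delta$ plus $a_0/m$ times a general member
of the linear system. Thus $F$ is dreamy. Choose a multiple $w$ of $\ord_F$ with
$w(I)/m=x-\psi(w)$. From $\psi\leq\phi_w+\psi(w)$ we get
\[
G(\phi_w)\geq G(\psi)-a\psi(w)>a\,w(I)/m>a_0\,w(I)/m=A_\Delta(w).
\]
Again $\beta(\ord_F)<0$, a contradiction. So $D\geq0$ on $\cH^T_\NA$.

Now let $w$ be invariant with $A_X(w)<\infty$, and let $\psi_j\in\cH^T_\NA$ converge
uniformly to $\phi_w$. Then
\[
0\leq D(\psi_j)\leq A_\Delta(w)+a\psi_j(w)-G(\psi_j)\longrightarrow\beta(w).
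\]
Therefore $A_\Delta(w)+a\phi(w)\geq G(\phi_w+\phi(w))$. We obtain \eqref{gapineq} by
applying Lemma \ref{monotone} $(2)$ to $\phi\leq\phi_w+\phi(w)$.
\end{proof}

\section{The zeros of $\beta$}

In this section we keep the assumptions of Proposition \ref{gap} and prove the
following.

\begin{prop}\label{zeros}
Let $v$ be a nontrivial invariant valuation with $A_X(v)<\infty$ and
$\beta(v)=0$. Then $v$ is a limit of valuations $\sigma\ord_F$, where $\sigma>0$ and $F$ is
an invariant dreamy divisor with $\beta(\ord_F)=0$.
\end{prop}

\subsection{Control of the remainder term}

The term $J$ in \eqref{gapineq} allows us to add an arbitrary divisor, with a
small coefficient, to the boundary.

\begin{lem}\label{count}
Let $v,w$ be invariant valuations of finite log discrepancy and let
$0\neq s_0\in H^0(X,k_0L)$. Then
\[
J(w,\phi_v)\geq2^{-n-1}\Big(\phi_v(w)+\frac{w(s_0)-v(s_0)}{k_0}\Big)\geq0 .
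\]
\end{lem}

\begin{proof}
Put $b=\phi_v(w)$ and let $2\tau$ be the expression in parentheses. By the
definition of $\phi_v$, we have $\tau\geq0$ and
\[
h(s):=w(s)+kb-v(s)\geq0\qquad\text{for }0\neq s\in H^0(X,kL).
\]
Let $k=2jk_0$ and $U=s_0^j\cdot H^0(X,\frac k2L)$. The same inequality in degree
$k/2$ gives $h\geq k\tau$ on $U\setminus\{0\}$.

Choose a basis $(e_i)$ of $H^0(X,kL)$ compatible with both $v$ and $w$. If $s$ is
a nonzero combination of vectors $e_i$ with $h(e_i)<k\tau$, then $v(s)=v(e_i)$
for one of those which occur in $s$, while $w(s)\leq w(e_i)$. Hence
$h(s)<k\tau$ and $s\notin U$. It follows that at least $\dim U$ of the $e_i$ satisfy
$h(e_i)\geq k\tau$. As $k\to\infty$, the average of $h(e_i)/k$ tends to
$J(w,\phi_v)$ by (P2), and $\dim U/\dim H^0(X,kL)$ tends to $2^{-n}$.
\end{proof}

Let $v$ be as in Proposition \ref{zeros}, so that $G(\phi_v)=A_\Delta(v)$. Combine
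Lemma \ref{count} with \eqref{gapineq} for $\phi=\phi_v$. For
$0<\e\leq2^{-n-1}c$ we obtain
\begin{equation}\label{perturb}
A_\Delta(w)-\frac{\e}{k_0}w(s_0)+(a-\e)\phi_v(w)\geq A_\Delta(v)-\frac{\e}{k_0}v(s_0)
\end{equation}
for all invariant $w$ with $A_X(w)<\infty$ and all $s_0$.

\begin{lem}\label{qm}
The valuation $v$ is quasi-monomial.
\end{lem}

\begin{proof}
We argue as in \cite{BlJ}. Let $\fa_\bullet$ be the graded sequence of valuation
ideals of $v$. By Xu's theorem \cite[Theorem 1.1]{Xu}, the log canonical
threshold of a graded sequence on a klt pair is computed by a quasi-monomial
valuation $w$. Normalize it by $w(\fa_\bullet)=1$. Then $w\geq v$ and
$A_\Delta(w)\leq A_\Delta(v)$. By Lemma \ref{invariant} we may replace $w$ by $\bar w$.
Since $\phi_v(w)=0$, inequality \eqref{perturb} gives $w(s_0)\leq v(s_0)$ for
every section $s_0$. Thus $w=v$.
\end{proof}

By Lemma \ref{invariant} there is an equivariant log resolution
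$\pi\colon Y\to X$, with an invariant simple normal crossing divisor $B_Y$
containing the exceptional locus and the transform of $\Delta$, such that
$v=v_\alpha$ is the monomial valuation along a stratum of $B_Y$. Here the weights
$\alpha\in\R^r_{>0}$ are independent over $\Q$. The monomial valuations
$v_{\alpha'}$ along the same stratum are all invariant.

Fix an effective exceptional divisor $N_Y$ and an integer $k_0$ such that
$k_0\pi^*L-N_Y$ is very ample. Fix a rational $\e$ as in \eqref{perturb}, so small
that $\e<\min(a,1)$ and that, with $\e'=\e/k_0$,
\[
A'(w):=A_\Delta(w)-\e'w(N_Y)>0
\]
for all nontrivial $w$ with $A_X(w)<\infty$. Put $a'=a-\e$.

\begin{lem}\label{almost}
For every $\eta>0$ there are a general member $H_Y\in\vert k_0\pi^*L-N_Y\vert$ and an
effective $\Gamma\sim_\Q a'L$ such that the pair $(X,B)$ with
\[
B=\Delta+\e'\pi_*H_Y+\Gamma\sim_\Q-K_X
\]
is klt and $A_B(v)<\eta$.
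\end{lem}

\begin{proof}
The sections of $k_0\pi^*L-N_Y$ form an invariant subspace of $H^0(X,k_0L)$. It
contains a section $s_0$ with $v(s_0)=v(N_Y)$, and $w(s_0)\geq w(N_Y)$ for all
$w$. So \eqref{perturb} gives
\begin{equation}\label{perturb2}
A'(w)+a'\phi_v(w)\geq A'(v)=:a'x_0 .
\end{equation}
Passing from $w$ to $\bar w$, we see that this holds for non-invariant $w$ as
well.

Let $\kappa>0$. Choose $\psi\in\cH^T_\NA$ with $\psi\leq\phi_v\leq\psi+\kappa$, and a rational
$x$ with $x_0-2\kappa<x<x_0-\kappa$. The trivial valuation in \eqref{perturb2} shows
that $x<\max\psi$. Let $I$ and $m>a'$ be as in Lemma \ref{LP}. If $w(I)>0$, rescale
$w$ so that $w(I)/m=x-\psi(w)$. Then
\[
A'(w)\geq a'\big(x_0-\kappa-\psi(w)\big)>a'w(I)/m .
\]
Hence $A'(w)-a'w(I)/m>0$ for all nontrivial $w$. For $w=v$ this quantity is at
most $a'(x_0-x)<2a'\kappa$, because $v(I)/m\geq x-\psi(v)\geq x$. We let $\Gamma$ be
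$a'/m$ times a general member of the linear system and apply Bertini's
theorem.
\end{proof}

If $v$ is a multiple of some $\ord_F$, we apply Lemma \ref{almost} with small
$\eta$ and then decrease $\Gamma$ slightly. Lemma \ref{extract} shows that $F$ is
dreamy. This proves Proposition \ref{zeros} for $r=1$.

\subsection{Finite generation}

Assume now that $r\geq2$. A {\em complement} of a pair $(Z,B)$ is an effective
$\Q$-divisor $C\sim_\Q-(K_Z+B)$ such that $(Z,B+C)$ is lc. We use two results of
Liu-Xu-Zhuang \cite[Lemma 3.2 and Theorem 4.2]{LXZ}.

\begin{enumerate}
\item[(L1)] Let $Z$ be $\Q$-factorial of Fano type, $B$ an effective $\Q$-divisor
and $F$ a reduced divisor on $Z$. There is $\eta_0\in(0,1)$, depending only on
$\dim Z$ and the coefficients of $B$, such that if $(Z,B+(1-\eta_0)F)$ has a
complement then so does $(Z,B+F)$.

\item[(L2)] Let $(X,\Delta)$ be a klt log Fano pair, and let $v$ be monomial on a
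log smooth model $(Y,B_Y)$. Suppose that $v$ is an lc place of a complement
whose strict transform dominates an effective ample $\Q$-divisor containing no
stratum of $B_Y$. Then $\gr_vR$ is finitely generated, where $R$ is the section
ring of a sufficiently divisible multiple of $-(K_X+\Delta)$.
\end{enumerate}

\begin{lem}\label{fg}
The ring $\gr_v\bigoplus_jH^0(X,jkL)$ is finitely generated for sufficiently
divisible $k$.
\end{lem}

\begin{proof}
We follow \cite[Section 3]{LXZ}. Let $\eta_0$ be the constant of (L1) for the
coefficients of $\Delta$ together with $\e'$. For an lc pair $(X,B)$ with $B$
effective, the function $f(\alpha')=A_B(v_{\alpha'})$ on $\R^r_{\geq0}$ is convex and
homogeneous, hence subadditive. It lies between $0$ and the linear function
$A_X(v_{\alpha'})$.

Let $\kappa>0$ and $C=1/\min_j\alpha_j$. By Kronecker's theorem there are real
numbers $q_i>C\kappa$ and vectors $p_i\in\Z^r_{>0}$, for $0\leq i\leq r$, such that the
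differences $p_i-q_i\alpha$ have norm less than $\kappa$ and contain $0$ in their
convex hull. In particular $\alpha$ is a non-negative combination of the $p_i$.
The vector $p_i-q_i\alpha+C\kappa\alpha$ has non-negative entries, so that
\[
f(p_i)\leq(q_i-C\kappa)f(\alpha)+f(p_i-q_i\alpha+C\kappa\alpha)\leq q_if(\alpha)+C'\kappa,
\]
where $C'$ is independent of $B$ and $\kappa$. We first choose $\kappa$ with
$C'\kappa<\eta_0/2$. Then we take $B$ from Lemma \ref{almost}, with $\eta$ so small that
$q_i\eta<\eta_0/2$ for all $i$.

Each $v_{p_i}$ is a positive integral multiple of $\ord_{F_i}$ for an exceptional
divisor $F_i$, and $A_B(F_i)<\eta_0$. Decreasing $\Gamma$ slightly, Lemma
\ref{extract} gives a model $Z$ of Fano type which extracts exactly these
divisors. Let $F$ be their reduced sum, and let $B_Z$ be the strict transform of
$\Delta+\e'\pi_*H_Y$. The crepant pull-back of $B$ to $Z$ dominates
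$B_Z+(1-\eta_0)F$. By (L1), the pair $(Z,B_Z+F)$ has a complement.

Pushing it forward, we obtain an lc pair $(X,B^+)$ with $K_X+B^+\sim_\Q0$ and
$B^+\geq\Delta+\e'\pi_*H_Y$, of which all the $F_i$ are lc places. By subadditivity
$A_{B^+}(v)=0$. The very ample divisor $H_Y$ is general and so contains no
stratum. Since $-(K_X+\Delta)\sim_\Q aL$, we conclude by (L2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{zeros}]
Take $k$ such that the ring in Lemma \ref{fg} is generated by its part with
$j=1$. Let $s_1,\dots,s_N$ be a basis of $H^0(X,kL)$ which consists of weight
vectors and is compatible with $v$. Every $s\in H^0(X,jkL)$ is a linear
combination of monomials in the $s_i$ whose values under $v$ are at least $v(s)$.
Hence, in the notation of \eqref{FS},
\[
\phi_v=\psi_{\lambda(\alpha)},\qquad\text{where }\lambda(\alpha')=\big(v_{\alpha'}(s_i)\big)_i .
\]
As the entries of $\alpha$ are independent over $\Q$, both $\lambda(\alpha')$ and
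$A_\Delta(v_{\alpha'})$ are linear on a neighborhood of $\alpha$. By \eqref{convex} the
function
\[
h(\alpha')=A_\Delta(v_{\alpha'})-G(\psi_{\lambda(\alpha')})
\]
is concave there. Since $\psi_{\lambda(\alpha')}\leq\phi_{v_{\alpha'}}$, we have
\[
h(\alpha')\geq\beta(v_{\alpha'})\geq0,\qquad h(\alpha)=\beta(v)=0 .
\]
A non-negative concave function which vanishes at an interior point vanishes
identically. So $\beta(v_{\alpha'})=0$ for all $\alpha'$ near $\alpha$. For rational
$\alpha'$ the valuation $v_{\alpha'}$ is divisorial, and its divisor is dreamy by the
case $r=1$.
\end{proof}

\section{The existence of the extremal metric}

\subsection{Equality case}

\begin{proof}[Proof of Theorem \ref{key}]
By \eqref{valuative} and Proposition \ref{gap}, the pair $(X,\Delta)$ is klt and
$D\geq0$. Suppose that $D(\phi)=0$. Take invariant valuations $w_j$ with
\[
A_\Delta(w_j)+a\phi(w_j)\to G(\phi).
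\]
By \eqref{gapineq}, $J(w_j,\phi)\to0$. This means that the potentials
$\phi_j=\phi_{w_j}+\phi(w_j)\geq\phi$ satisfy $E(\phi_j)\to E(\phi)$. By (P1), the
Dirac masses $\delta_{w_j}=\MA(\phi_j)$ converge to $\MA(\phi)$. As $X^\an$ is
compact, $\MA(\phi)=\delta_v$ for a point $v$, and $w_j\to v$. Moreover
\[
\phi(w_j)=\int\phi_j\MA(\phi_j)\longrightarrow\phi(v).
\]
Thus $A_\Delta(w_j)$ is bounded, and so is $A_X(w_j)$ because the pair is klt. The
log discrepancy is lower semicontinuous on $X^\an$ and is infinite at the
points which are not valuations \cite{BJ2}. So $v$ is an invariant valuation
with
\[
A_\Delta(v)\leq G(\phi)-a\phi(v).
\]
By (P1) and (P2) we have $\phi=\phi_v+\phi(v)$. Hence $\beta(v)\leq0$, and so
$\beta(v)=0$.

If $v$ is not toric, then $v(f)\neq0$ for some $f\in K^T$. The same holds for all
nearby valuations. Proposition \ref{zeros} then gives an invariant dreamy $F$
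such that $\ord_F$ is not toric and $\beta(\ord_F)=0$. This contradicts
\eqref{valuative}. So $v$ is toric.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The implication $(1)\Rightarrow(2)$ is the theorem of Stoppa-Sz\'ekelyhidi
\cite{SS}, and $(2)\Rightarrow(3)$ is trivial. Assume $(3)$. In particular
$(X,\Delta)$ is klt.

We first claim that if $u\in\cE^T$, and $\chi\geq u$ is smooth and invariant with
$\omega_\chi\geq0$, then
\begin{equation}\label{weak}
M(u)\geq\Lambda(u)-G(\chi)+c\,\big(E(\chi)-E(u)\big).
\end{equation}
Take $u_j\in\cH^T$ with $u_j\to u$ and $M(u_j)\to M(u)$. Hartogs' lemma gives
$u_j\leq\chi+\e_j$ with $\e_j\to0$. By Proposition \ref{decomposition} and Lemma
\ref{monotone},
\[
M(u_j)\geq\Lambda(u_j)-G(\chi)-a\e_j+c\,\big(E(\chi)+\e_j-E(u_j)\big).
\]
Both $E$ and $\Lambda$ are continuous on $\cE^T$ \cite{BBEGZ}, and the claim follows.

Suppose that there is no extremal metric. Let $(u_t)$ be the ray of Lemma
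\ref{ray}, and let $\phi$ be its potential. By (P3), $E(\phi)\geq0$. The slope
formula of \cite[Section 5]{BBJ}, for the klt log Fano pair $(X,\Delta)$, says that
$\Lambda(u_t)/t$ converges to the infimum of $A_\Delta+a\phi$ over the divisorial
valuations. This limit is at least $\Lambda(\phi)$.

Let $\psi=\psi_\lambda\in\cH^T_\NA$ satisfy $\psi\geq\phi$. By (P3) we may apply
\eqref{weak} to $u_t$ and $\chi_{t\lambda}+C$, with $C$ independent of $t$. Dividing by
$t$ and letting $t\to\infty$, we get
\[
0\geq\Lambda(\phi)-G(\psi)+cE(\psi).
\]
As $\psi$ decreases to $\phi$, this becomes
\[
0\geq D(\phi)+cE(\phi).
\]
Both terms are non-negative, so both vanish. Thus the ray is maximal, and by
Theorem \ref{key} its potential is $\phi_v$ plus a constant, with $v$ toric. A
maximal ray is determined by its potential, so $(u_t)$ is generated by an
element of the Lie algebra of $T$. Hence $u_t\in O$, which contradicts
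$d_1(u_t,O)\to\infty$. \qed

\subsection{Proof of Theorem \ref{cscK}}

A cscK manifold is K-polystable by \cite{BDL20}. Conversely, let $(X,L)$ be
K-polystable, where now all test configurations are allowed. The Futaki
invariant vanishes, so $\ell\equiv\bar S$ and $\fM$ is big. Choose $a$ and $\Delta$ as
before. It is enough to prove that $(X,\Delta)$ is klt. Indeed, $X$ is then of
Fano type, and Theorem \ref{main} gives an extremal metric, whose scalar
curvature is the constant $\ell$.

Formula \eqref{MNA} defines $M$ on all non-Archimedean potentials of finite
energy, and its part $R_{K_X}+\bar SE$ is strongly continuous \cite{BJ22}. By
Trusiani's solution of the regularization conjecture \cite{Tr}, every such
potential is a strong limit of potentials of test configurations along which
the entropy term converges. Hence $M\geq0$ on all of them.

Suppose that $A_\Delta(F)\leq0$ for some prime divisor $F$ over $X$, which we may
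take to be invariant. Let $\psi_j\in\cH^T_\NA$ decrease to $\phi_F\geq0$. Proposition
\ref{NAdecomposition} gives
\[
(R_{K_X}+\bar SE)(\psi_j)=-\int w(\Delta)\MA(\psi_j)+a\int\psi_j\MA(\psi_j)-G(\psi_j).
\]
Here $\MA(\psi_j)\to\delta_{\ord_F}$ and $\int\psi_j\MA(\psi_j)\to0$. The function
$w\mapsto w(\Delta)$ is lower semicontinuous, and $G(\psi_j)\geq cE(\phi_F)$. In the
limit we find
\[
M(\phi_F)\leq A_\Delta(F)-cE(\phi_F)<0,
\]
a contradiction. So $(X,\Delta)$ is klt. \qed

\end{document}
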